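\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{lm}{Lemma}
\newtheorem{Theorem}{Theorem}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\proj}{\mathbf{P}}
\newcommand{\oh}{\mathcal{O}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\fY}{\mathfrak{Y}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fj}{\mathfrak{j}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\bZ}{\mathsf{Z}}
\newcommand{\GW}{\mathsf{GW}}
\newcommand{\PT}{\mathsf{PT}}
\newcommand{\Mbar}{\overline{M}{}'}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Chow}{Chow}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\res}{res}

\begin{document}

\title{Gromov-Witten theory and Donaldson-Thomas theory in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
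\maketitle

\section{Introduction}

\subsection{Overview}

Let $X$ be a nonsingular projective 3-fold over an algebraically closed field $k$. Curves on $X$ can be counted as maps, in Gromov-Witten theory, or as sheaves, in Donaldson-Thomas theory. For $k=\C$, Maulik, Nekrasov, Okounkov, and Pandharipande conjectured that the two counts agree after the substitution $-q=e^{iu}$ \cite{MNOP1,MNOP2}. They proved the toric local Calabi-Yau case \cite[Theorem 3]{MNOP1}. Pardon has since proven the conjecture, in its stable pairs form, for all complex 3-folds with nef anticanonical bundle \cite{Par}.

Both counts are also defined in characteristic $p$. If $X$ lifts to characteristic 0, they equal the counts on the lift. However, many 3-folds do not lift. There are Calabi-Yau examples \cite{Hir,Sch}, and there are rational examples for every $p$ \cite{AZ}. Results over $\C$ do not apply to them.

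We prove the correspondence, for stable pairs and primary insertions, for {\em every} nonsingular projective 3-fold in {\em every} characteristic. There is no hypothesis on liftability, on the canonical bundle, or on $p$. For $p>0$, the correspondence holds already modulo rational equivalence on the Chow variety.

\subsection{GW theory}

Let $H^*(X)$ denote cohomology with $\Q_\ell$-coefficients, where $\ell$ is invertible in $k$. All Chow groups have rational coefficients. For a 1-cycle $z$, let
$$c(z)=\int_z c_1(T_X).$$
Let $\beta\in H^4(X)$ be a nonzero curve class, and let $\Chow(X,\beta)$ be the variety of effective 1-cycles of class $\beta$.

Let $\Mbar_{g,r}(X,\beta)$ be the moduli stack of stable maps with possibly disconnected domains and no contracted connected components. In characteristic $p$, inseparable maps can have infinitesimal automorphisms, so the stack need not be Deligne-Mumford. The obstruction theory of \cite{Beh} still defines a virtual class, which can be pushed forward, see \cite{Po} and Section \ref{moduli}. Let $\pi$ denote the map to the Chow variety. We define
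$$\GW(X)_\beta=\sum_g u^{2g-2}\,\pi_*[\Mbar_{g}(X,\beta)]^{vir}$$
and, for $\gamma_i\in H^*(X)$,
$$\bZ'_{GW}(X;u\,|\,\gamma_1,\dots,\gamma_r)_\beta=\sum_g u^{2g-2}\int_{[\Mbar_{g,r}(X,\beta)]^{vir}}\prod_{i=1}^r \mathrm{ev}_i^*\gamma_i .$$

\subsection{DT theory}

A {\em stable pair} is a pure 1-dimensional sheaf $F$ together with a section whose cokernel has dimension 0. Let $P_n(X,\beta)$ be the moduli space of stable pairs with $[F]=\beta$ and $\chi(F)=n$. Its virtual class is obtained from the deformation theory of the complex $I=[\oh_X\to F]$ with trivial determinant \cite{PT,HT}. We define
$$\PT(X)_\beta=\sum_n q^n\,\pi_*[P_n(X,\beta)]^{vir}$$
and
$$\bZ_{P}(X;q\,|\,\gamma_1,\dots,\gamma_r)_\beta=\sum_n q^n\int_{[P_n(X,\beta)]^{vir}}\prod_{i=1}^r\tau_0(\gamma_i).$$
Here, $\tau_0(\gamma)$ is the push-forward along $X$ of $\ch_2(\mathbb F)\cdot\gamma$, where $\mathbb F$ is the universal sheaf. For complex Calabi-Yau 3-folds, $\bZ_P$ equals the reduced ideal sheaf series $\bZ'_{DT}$ of \cite{MNOP1} by \cite{Br,Toda}.

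\subsection{The correspondence}

A pair of series $(G,P)\in\Q((u))\times\Q((q))$ is {\em matched of weight $c$} if $P$ is the expansion of a rational function and
$$(-iu)^{c}\,G(u)=(-q)^{-c/2}\,P(q)\qquad\text{for }-q=e^{iu}.$$
Matched pairs of weight $c$ form a $\Q$-vector space. Products of matched pairs are matched, and the weights add.

\begin{Theorem}\label{cyc}
Let $X$ be a nonsingular projective 3-fold over an algebraically closed field of characteristic $p>0$. There are finitely many classes $\alpha_i\in A_{c(\beta)}(\Chow(X,\beta))$ and matched pairs $(G_i,P_i)$ of weight $c(\beta)$ for which
$$\GW(X)_\beta=\sum_i G_i(u)\,\alpha_i,\qquad \PT(X)_\beta=\sum_i P_i(q)\,\alpha_i .$$
\end{Theorem}

The numerical correspondence follows. In characteristic 0, it is obtained by reduction modulo a prime.

\begin{Theorem}\label{num}
Let $X$ be a nonsingular projective 3-fold over any algebraically closed field. Then $\bZ_P(X;q\,|\,\gamma_1,\dots,\gamma_r)_\beta$ is a rational function of $q$, and
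$$(-iu)^{c(\beta)}\,\bZ'_{GW}(X;u\,|\,\gamma_1,\dots,\gamma_r)_\beta=(-q)^{-c(\beta)/2}\,\bZ_P(X;q\,|\,\gamma_1,\dots,\gamma_r)_\beta$$
for $-q=e^{iu}$.
\end{Theorem}

The stable pairs form of \cite[Theorem 3]{MNOP1} is the case where $k=\C$ and $X$ is the projective completion of the canonical bundle of a toric Fano surface. We do not treat descendents, and we do not compare ideal sheaves with stable pairs in characteristic $p$.

\subsection{Integrality}

Let $X$ be a Calabi-Yau 3-fold in characteristic $p$, for example one of the 3-folds of \cite{Hir,Sch}. The stable pairs invariants are integers, and $\bZ'_{GW}$ is even in $u$. By Theorem \ref{num}, $\bZ'_{GW}(X;u)_\beta$ is a rational function of $q$, invariant under $q\mapsto 1/q$, with an integral expansion at $q=0$. In particular, the powers of $p$ contributed to denominators by infinitesimal automorphisms disappear in the variable $q$.

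\subsection{Earlier work and method}

Over $\C$, the correspondence was proven for local curves in \cite{BP,OP}, for toric 3-folds in \cite{MOOP}, for Fano and Calabi-Yau complete intersections in products of projective spaces in \cite{PP}, and for toric pairs in \cite{MR}. The closest result is \cite{Par}. The only case used in our proof is that of local curves.

We follow the strategy of Pardon, which goes back to Ionel and Parker \cite{IP}. A neighborhood of each cycle is deformed, in a way which depends upon the cycle, until the curves become transverse. Multiple curves are then treated by induction on the multiplicity and comparison with an equivariant local curve.

Pardon's implementation is analytic, and his transversality theorem is not available in characteristic $p$. We instead deform formal neighborhoods over a single affine model of the Chow variety and algebraize the resulting moduli spaces (Section \ref{formal}). Transversality becomes a consequence of Nakayama's lemma (Section \ref{trans}). Curves with $c<0$, which are excluded in \cite{Par}, are shown not to contribute in Section \ref{neg}.

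\section{Cycles}

\subsection{Moduli spaces}\label{moduli}

Let $Y$ be a projective scheme over a Noetherian base. Stable maps to the fibers of $Y$, of fixed genus and degree, form a proper stack with finite diagonal \cite{AO}. The stack is the quotient of a quasi-projective scheme by a linearized action. Stable pairs with fixed invariants form a projective scheme.\footnote{The following construction is independent of the characteristic. Take $Y=\proj^N$ and $j'\gg j\gg0$, and let $V$ have dimension $\chi(F(j))$. Linearize the action of $GL(V)$ on the Quot scheme of $\oh\oplus V\otimes\oh(-j)$ by $\det H^0(F(j'))\otimes(\det V)^{-2}$. For $V'\subset V$, let $F'$ be generated by $V'$, and let $F''$ be generated by $V'$ and the section. Semistability means $\chi(F'(j'))\geq2\dim V'$ and $\chi((F/F'')(j'))\leq2\dim V/V'$ for all $V'$. The second condition forces a 0-dimensional cokernel. The first then forces $V=H^0(F(j))$ and purity. Conversely, stable pairs are stable.}

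We use Chow groups of schemes of finite type over a regular base \cite[Chapter 20]{Ful}, extended to quotient stacks as in \cite{EG1}. For a representable proper surjection $M'\to M$, the sequence
\begin{equation}\label{kim}
A_*(M'\times_M M')\to A_*(M')\to A_*(M)\to0
\end{equation}
is exact. For stacks, apply \cite{Kim} to the approximating spaces. If $M$ has finite diagonal and is proper over a scheme $Z$, we may take $M'$ to be a scheme \cite{Ols}. Then \eqref{kim} defines the push-forward $A_*(M)\to A_*(Z)$, which commutes with flat pull-backs, Gysin maps, and specialization.

\subsection{Slices}\label{slices}

A {\em system of slices} on a smooth family of 3-folds is a finite list of effective relative Cartier divisors $D_i$ with morphisms $\phi_i:D_i\to\proj^{N_i}$. Let $z$ be a 1-cycle meeting each $D_i$ properly. The Chow forms of the 0-cycles $\phi_{i*}(D_i\cdot z)$ define a point in a product $\Pi$ of projective spaces. We call the point the {\em slice} of $z$.

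The slice is defined in families. Let $\cG$ be $Rf_*\oh$ for a family of maps $f$, or the sheaf $F$ for a family of pairs. We take the Chow divisor of the perfect complex $R\phi_{i*}(\cG|_{D_i})$, see \cite{KM}. Its effectivity may be checked over an Artin local ring $O$. Let $t$ be a local equation of $D_i$ at a point $x\in z$, and let $\lambda$ be a variable linear form on $\proj^{N_i}$, lifted to a function near $x$. The contribution of $x$ is the restriction to $t=0$ of the determinant of $\lambda$ on the perfect $O[[t]]$-complex $\widehat\cG_x$. The determinant is regular for $t\neq0$, where the complex is a vector bundle, and invertible for $\lambda(x)\neq0$. The remaining locus has codimension 2, so the determinant is regular.

Let $\mathcal X\to B$ be a smooth projective family of 3-folds over a nonsingular projective variety, and consider cycles of a fixed degree in the fibers. A general hypersurface section of high degree meets all the cycles properly and separates any two given cycles. By Noetherian induction, there is a system of slices which separates all the cycles. The image of the cycles in $B\times\Pi$ is a model of the relative Chow variety. Any two models, including the classical one, are dominated by a third via finite radicial maps. Hence, they have the same Chow groups.

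\subsection{Insertions}

\begin{lm}\label{ins}
Theorem \ref{cyc} implies Theorem \ref{num}.
\end{lm}

\begin{proof}
For a subvariety $V$ of a moduli space of maps or pairs, push forward the $r$-fold fiber power of the universal cycle over $V$ to $X^r$. The operation respects rational equivalence. For maps, it is a flat pull-back followed by a push-forward. For pairs, it is given by the product of $r$ copies of $\ch_2(\mathbb F)$. By \eqref{kim}, we obtain a homomorphism
$$A_*(\Chow(X,\beta))\to A_{*+r}(X^r).$$
Pairing the images of $\GW(X)_\beta$ and $\PT(X)_\beta$ with $\gamma_1\otimes\dots\otimes\gamma_r$ yields $\bZ'_{GW}$ and $\bZ_P$. Theorem \ref{num} follows for $p>0$.

In characteristic 0, $X$ descends to a smooth projective family over a discrete valuation ring with residue characteristic $p\neq0,\ell$. The cohomologies of the geometric fibers are isomorphic and the virtual classes specialize. Hence, both series are unchanged by reduction.
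\end{proof}

\subsection{Local curves}

Let $N$ be the total space of a rank 2 bundle on a nonsingular connected projective curve $C$. Let $Z_N$ be the variety of proper effective 1-cycles on $N$ of degree $m$ over $C$. The only fixed point of the scaling action of $\mathbf G_m$ on $Z_N$ is $mC$. By the localization theorem \cite{EG2},
$$A_*^{\mathbf G_m}(Z_N)[t^{-1}]=\Q[t,t^{-1}]\cdot[mC].$$
Setting $t=1$ defines a linear functional $\res$ on $A_*^{\mathbf G_m}(Z_N)$.

\begin{lm}\label{lc}
In every characteristic, the equivariant classes of $N$ yield a matched pair $(\res\GW,\res\PT)$ of weight $c(mC)$.
\end{lm}

\begin{proof}
Over $\C$, the two series are the residue invariants of $N$ by virtual localization \cite{GP}. The bundle deforms equivariantly to a sum of line bundles. The assertion is then the correspondence for local curves of \cite{BP,OP}, transferred to stable pairs in \cite[Section 5]{MPT}. In characteristic $p$, lift $(C,N)$ to the Witt vectors. Specialization preserves the equivariant virtual classes and the class $[mC]$, and hence preserves both series.
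\end{proof}

\section{Formal 3-folds}\label{formal}

\subsection{Counting problems}\label{problems}

From now on, $K$ denotes an algebraically closed field of characteristic $p>0$. A {\em base} is the completion $R$ of a smooth equidimensional $K$-algebra along an ideal $\fa$. The Frobenius endomorphism of $R$ is finite, and the same holds for completions of $R$-algebras of finite type. For such rings, the ordinary module of differentials is finitely generated. Completion is flat and has bijective relative Frobenius, so its cotangent complex vanishes. We therefore need not distinguish between ordinary and continuous differentials. In particular, $\Omega_R$ is projective of rank $\dim R$.

A {\em formal 3-fold} over $R$ is a Noetherian formal scheme $\fX\to\Spf R$ which is locally a completion of a smooth $R$-scheme of relative dimension 3, and whose reduced subscheme $X_1$ is projective over $R/\fa$ with fibers of dimension at most 1. Let $X_j\subset\fX$ be defined by the $j^{th}$ power of the ideal of $X_1$.

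A {\em problem} consists of a formal 3-fold $\fX$ with a system of slices, a morphism $s:\Spec R/\fa\to\Pi$, and, for each geometric point $a$ of $\Spec R/\fa$, a nonzero effective 1-cycle $z_a$ on $\fX_a$ with slice $s(a)$. We impose two conditions.
\begin{itemize}
\item[(a)] The divisor $D=\sum D_i$ is ample on $X_1$, and $D\cap X_1$ is finite over $R/\fa$. The degree $d=D\cdot z_a$ and the number $c=c(z_a)$ are independent of $a$.
\item[(b)] For each $g$, the families of genus $g$ stable maps over $R/\fa$-schemes with cycles $z_a$ and slice $s$ all factor through a single $X_j$. Among families with slice $s$, having cycle $z_a$ is an open and closed condition. The same holds for stable pairs for each $n$.
\end{itemize}
A Cohen-Macaulay curve of degree at most $d$ in a fiber $\fX_a$ lies in $X_d$, as can be checked at the generic points of the curve.

A problem is {\em local} if $R=K[[x_1,\dots,x_r]]$ and $\fa$ is the maximal ideal. There is then a single cycle $z$, and we complete $\fX$ along its support.

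{\em Algebraic} problems arise from the families $\mathcal X\to B$ of Section \ref{slices}. Choose slices separating all cycles of the given degree. Let $Z^{alg}$ be an open subset of the relative Chow variety on which $c$ is constant. It is the intersection of the Chow variety with an open set $U\subset B\times\Pi$. By \cite{Jou}, there is a vector bundle torsor $J\to U$ with $J$ affine. Let $Z'\subset J$ be the preimage of $Z^{alg}$. We take $R$ to be the completion of $\oh(J)$ along $Z'$, and $\fX$ to be the completion of $\mathcal X\times_BJ$ along the support of the cycles parameterized by $Z'$. Condition (b) holds since the moduli spaces of $\mathcal X$ are of finite type.

\begin{lm}\label{ext}
Deformations of a problem over $R[[b_1,\dots,b_r]]$ are unobstructed. Every class in $H^1(X_j,T_{\fX/R})$ is the restriction of the class of a first order deformation.
\end{lm}

\begin{proof}
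Coherent sheaves on the schemes $X_j$ have no $H^2$, so the restriction maps on $H^1$ are surjective. Hence, coherent sheaves on $\fX$ have no $H^2$, and $H^1(\fX,T_{\fX/R})$ surjects onto $H^1(X_j,T_{\fX/R})$. The obstructions to extending $D_i$ and $\phi_i$ lie in the first cohomology of coherent sheaves on the affine formal scheme $D_i$, and therefore vanish. Conditions (a) and (b) concern only the restriction to $R/\fa$.
\end{proof}

\subsection{Algebraization}

Fix a problem. The completion of $\Spec R\times\Pi$ along the graph of $s$ is an affine formal scheme $\widehat S=\Spf\Lambda$. Let $\fj\subset\Lambda$ be the ideal of the graph, and let
$$S=\Spec\Lambda .$$
The scheme $S$ is regular, and its closed points lie in $V(\fj)$. The map $S\to\Spec R\times\Pi$ is flat with vanishing cotangent complex.

Let $\widehat M$ be the functor of stable maps of genus $g$, or of stable pairs with $\chi=n$, in the fibers of $\fX$ with cycles $z_a$. The slice defines a map $\widehat M\to\widehat S$. If the families over $\Lambda/\fj$ factor through $X_j$, then the families over $\Lambda/\fj^i$ factor through $X_{ij}$. By (b), $\widehat M$ is therefore adic and proper over $\widehat S$.

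Let $\cY\subset\fX\times_R\widehat S$ be a closed formal subscheme which is adic over $\widehat S$. Its infinitesimal neighborhoods are projective over $\widehat S$ by (a). By Grothendieck's existence theorem, they are the completions of projective $S$-schemes
$$Y=Y_1\subset Y_2\subset\cdots$$
with fibers of dimension at most 1. Let $\fY$ be the union of the $Y_j$. The slices algebraize to slices on $\fY$.

\begin{lm}\label{smooth}
The formal scheme $\fY$ is locally a completion of a smooth $S$-scheme of relative dimension 3.
\end{lm}

\begin{proof}
We need only work near a closed point $y\in Y$. Since $y$ lies over $V(\fj)$, the completed local rings of $\fY$ and $\fX\times_R\widehat S$ at $y$ agree. They are power series rings in three variables over the completed local ring of $S$. Three functions whose differentials span the relative cotangent space define, near $y$, an unramified map $\fY\to\mathbf A^3_S$. Locally, this map factors as a closed embedding of $\fY$ in the completion of an \'etale $\mathbf A^3_S$-scheme along $Y$. The ideal of the embedding vanishes in the completed local ring at $y$. Since the completion is regular, the ideal vanishes near $y$.
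\end{proof}

\begin{lm}\label{alg}
There is a choice of $\cY$ with the following properties.
\begin{itemize}
\item[(i)] Every $\widehat M$ is the completion of a proper $S$-stack $M$, open and closed in the stack of stable maps (or pairs) in the fibers of $\fY$ whose slice is the given map $S\to\Pi$.
\item[(ii)] Whether a geometric point belongs to $M$ depends only upon its cycle.
\item[(iii)] Every cycle which occurs is represented by a stable map whose genus lies in a fixed finite set.
\end{itemize}
\end{lm}

\begin{proof}
First fix $\widehat M$. The universal curve, or the support of the universal sheaf, is adic and proper over $\widehat S$. By the theorem on formal functions, its scheme-theoretic image in $\fX\times_R\widehat S$ is adic over $\widehat S$. Let $\cY$ contain the image.

The maps or pairs in $Y_j$ with the given slice form a proper $S$-stack. The open and closed part of the fiber over $V(\fj)$ specified by (b) extends uniquely to an open and closed substack, with completion $\widehat M$. The inclusions of these substacks for increasing $j$ are isomorphisms on completions, hence isomorphisms \cite{Ols}. We obtain $M$.

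A geometric point lies in $M$ exactly when its limit, along a discrete valuation ring centered in $V(\fj)$, has cycle $z_a$. The limit cycle depends only upon the generic cycle, which proves (ii).

Let $z=\sum m_iC_i$ occur. The flat limit of $C_i$ has degree at most $d$ and, apart from embedded points, lies in the fixed projective scheme $X_d$. Hence, the arithmetic genus of $C_i$ is bounded independently of $M$ and $\cY$. The disjoint union of $m_i$ copies of the normalization of each $C_i$ is then a stable map of bounded genus representing $z$, which proves (iii).

Finally, take $\cY$ to be the union of the images for these finitely many genera. The image for any other $M$ is contained set-theoretically in $Y$, and therefore lies in some $Y_j$.
\end{proof}

We call the cycles occurring in Lemma \ref{alg} the {\em cycles of the problem}. Each specializes to some $z_a$. They lie over a closed subset $Z\subset S$, and there are finitely many over each geometric point of $Z$.

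\subsection{Virtual classes}

The map $M\to\Spec R$ need not be of finite type. However, if $M$ is locally embedded in a smooth $S$-scheme $A$, then $A$ is formally smooth over $R$ and $\Omega_{A/R}$ is locally free of finite rank. The truncated cotangent complex and the intrinsic normal cone $[C_{M/A}/T_{A/R}]$ are therefore obtained exactly as in \cite{BF}. For stable maps, we always work relative to the stack of prestable curves as well.

On $\widehat M$, we have the usual perfect obstruction theories relative to $R$, with tangent complexes
\begin{equation}\label{tvir}
R\pi_*f^*T_{\fX/R}\qquad\text{and}\qquad R\pi_*R\mathcal{H}om(I,I)_0[1].
\end{equation}
The maps to the cotangent complex are obtained, by the projection formula, from the differential of $f$ and the Atiyah class of $I$.

For pairs, neither characteristic 0 nor properness of the 3-fold is required here. The trace splits since $I$ has rank 1, and the traceless complex is supported on the support of $F$. The remaining assertions of \cite{PT} are local. The sheaves $\mathcal{E}xt^i(I,I)_0$ vanish for $i\neq1,2$ and have finite support for $i=2$, so the second complex in \eqref{tvir} has amplitude $[0,1]$. On the spectrum of an affine chart, the groups $\mathrm{Ext}^{i}(I,\oh)$ with supports in the curve vanish for $i\leq1$ by depth. Hence, a deformation of $I$ with trivialized determinant has a unique map to $\oh$ which equals the trivialization off the curve, and so comes from a deformation of the pair.

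By the existence theorem \cite{Ols}, the obstruction theories algebraize to $M$. We obtain classes $[M]^{vir}$ of dimension
$$e=\dim R+c .$$
Pushing forward to $Z$ and summing as before defines series $\GW$ and $\PT$ with coefficients in $A_e(Z)$. The problem is {\em matched} if
$$(\GW,\PT)=\sum_i(G_i,P_i)\,\alpha_i$$
for finitely many $\alpha_i\in A_e(Z)$ and matched pairs $(G_i,P_i)$ of weight $c$.

By Siebert's formula \cite{Sie}, a virtual class depends only upon the intrinsic normal cone and the $K$-theory class of the obstruction theory. To prove compatibility with a flat pull-back, we need only compare these two objects.

\begin{lm}\label{prop}
The virtual classes have the following properties.
\begin{itemize}
\item[(i)] The stack $M$ and the class $[M]^{vir}$ do not depend upon the slices.
\item[(ii)] For a problem over $R[[b]]$, the Gysin restrictions of the classes to $b=0$ are the classes of the restricted problem. The classes are compatible with extension of $K$.
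\item[(iii)] A local problem is matched if the local problems defined by the connected components of its cycle are matched.
\item[(iv)] For an algebraic problem, the classes are the pull-backs of the usual classes on $Z^{alg}$ by the flat map $S\to B\times\Pi$. The pull-back $A_*(Z^{alg})\to A_*(Z)$ has a left inverse.
\end{itemize}
\end{lm}

\begin{proof}
(i) The ring $\Gamma(\widehat M,\oh)$ is finite over $\Lambda$, and $M$ is the unique proper algebraization of $\widehat M$ over this ring \cite{HR}. The cone and the obstruction theory depend only upon $M\to\Spec R$ and $\fX$.

(ii) The obstruction theories commute with base change. The Gysin compatibility is the base change property of \cite[Proposition 7.2]{BF}, applied to the regular embedding $\{b=0\}\subset S$. A field extension induces a flat base change of $S$.

(iii) Consider two disjoint cycles $z'$ and $z''$. Each defines a problem with the restricted slices: condition (b) for $z'$ follows by adding a fixed map or pair representing $z''$. Over $R\,\widehat\otimes_K R$, take the disjoint union of the two formal 3-folds, pulled back from different factors. The moduli spaces, cones, and obstruction theories are completed products, so the series are exterior products. Now restrict to the diagonal by (ii), and push forward along multiplication of Chow forms using (i).

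(iv) Since the slices separate cycles, $M$ is the base change to $S$ of the moduli space of $\mathcal X/B$. The cones and the complexes \eqref{tvir} pull back. The graph of $J\to\Pi$ defines a regular embedding $\Spec R\to S$. Composing the flat pull-back with the Gysin map of the graph gives the pull-back $A_*(Z^{alg})\to A_*(Z')$, which is an isomorphism.
\end{proof}

\subsection{Localization at a point}

Let $\eta:\Spec K'\to Z$ be a geometric point. Let $R_\eta$ and $\Lambda_\eta$ be the completions of $R\otimes_KK'$ and $\Lambda\otimes_KK'$ along the kernels of their maps to $K'$. These are power series rings over $K'$ with cotangent spaces $\Omega_R\otimes K'$ and $\Omega_\Lambda\otimes K'$. In particular, $\dim R_\eta=\dim R$. The scheme $S_\eta=\Spec\Lambda_\eta$ is the completion of $\Spec R_\eta\times\Pi$ at a point.

The map $S_\eta\to S$ is flat, since it sends regular parameters at $\eta$ to part of a regular system of parameters. Its fiber $F_\eta$ over the image of $\eta$ has the same dimension as the closure of this point, which we denote by $\dim\eta$.

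\begin{lm}\label{loc}
Each cycle $z$ of the problem over $\eta$ defines a local problem over $R_\eta$, whose closed fiber is the completion of $\fY_\eta$ along $z$. The sum of the classes of these local problems is the pull-back of $(\GW,\PT)$ to $S_\eta$.
\end{lm}

\begin{proof}
Let $\Lambda^{(i)}$ be the quotient of $\Lambda\otimes_R\Lambda$ by the $i^{th}$ power of the ideal of the diagonal. It is finite over $\Lambda$ for both algebra structures. The two pull-backs of $\cY$ are closed in the same formal scheme $\fX\times_R\Spf\Lambda^{(i)}$, and their ideals agree modulo a nilpotent ideal. Hence, their infinitesimal neighborhoods are cofinal in one another. After algebraization, the two pull-backs of $\fY$ to $\Spec\Lambda^{(i)}$ are canonically isomorphic, together with their slices.

It follows that two maps from an Artin scheme to $S$, which agree on the reduced point and agree over $\Spec R$, pull back $\fY$ to the same formal scheme. The pull-back of $\fY$ to $\Spf\Lambda_\eta$ therefore descends to $\Spf R_\eta$, by restriction to a section. By Lemma \ref{smooth}, the result is a formal 3-fold. We complete it along $z$.

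By Lemma \ref{alg}, the formal moduli spaces of the new problem are the completions of the open and closed parts of $M\times_SS_\eta$ determined by $z$. Condition (b) follows. The cone of $M\times_SS_\eta$ over $R_\eta$ is the flat pull-back of the cone of $M$ over $R$, and the complexes \eqref{tvir} pull back. So do the virtual classes.
\end{proof}

\section{Transversality}\label{trans}

\subsection{Regular problems}

For a proper curve $C\subset\fX_a$, possibly nonreduced, the tangent sequence
\begin{equation}\label{tan}
0\to T_{\fX/R}\to T_\fX\to T_R\otimes\oh_\fX\to0
\end{equation}
defines a Kodaira-Spencer map $T_{R,a}\to H^1(C,T_{\fX/R}|_C)$. A problem is {\em regular} if the map is surjective for all $a$ and all $C$ of degree at most $d$.

\begin{lm}\label{reg}
Every problem over $R$ extends to a problem over $R[[b_1,\dots,b_r]]$ for which the directions $\partial/\partial b_i$ alone give regularity. The localizations of a regular problem are regular.
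\end{lm}

\begin{proof}
Choose generators of the finite $R$-module $H^1(X_d,T_{\fX/R})$ and apply Lemma \ref{ext}. Embedded and isolated points do not affect $H^1(C,T_{\fX/R}|_C)$, so we may assume $C\subset X_d$. The generators then span, since $H^1$ is right exact and commutes with base change.

The sequence \eqref{tan} algebraizes on each $Y_j$ and induces the Kodaira-Spencer maps of the localizations. Let $C\subset\fY_\eta$ have degree at most $d$. Take the closure of $C$ over a discrete valuation ring centered in $V(\fj)$. The cokernel of the Kodaira-Spencer map is a finite module which vanishes at the closed point. It is 0 by Nakayama's lemma.
\end{proof}

\subsection{Dimension}

A cycle $\sum m_iC_i$ is {\em semi-Fano} if $c(C_i)\geq0$ for all $i$. Let $Z^-\subset Z$ be the set of points over which some cycle of the problem is not semi-Fano. In a family of stable maps, having a component with $c<0$ is a closed condition. Hence, $Z^-$ is closed by Lemma \ref{alg}(iii). If all the $z_a$ are semi-Fano, then $Z^-$ is empty.

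\begin{lm}\label{dim}
Let $z=\sum m_iC_i$ be a cycle of a regular problem lying over $\eta$. Let $C$ be its reduced support.
\begin{itemize}
\item[(i)] We have $\dim\eta\leq\dim R+c(C)$, with strict inequality if $C$ is singular.
\item[(ii)] If $\eta$ is a generic point of $Z^-$ and $z$ is not semi-Fano, then $C$ is nonsingular.
\end{itemize}
\end{lm}

\begin{proof}
We work in the local problem at $(\eta,z)$. Let $\widetilde C$ be the normalization of $C$. Consider a factorization
$$\widetilde C\to C'\xrightarrow{f}C$$
in which $C'$ is $\widetilde C$, or is obtained from $\widetilde C$ by identifying two marked points, or by making an ordinary cusp at one marked point. If $C$ is singular, one of the last two choices is available. Let $\Sigma$ be the set of marked points.

Let $\cD$ be the formal deformation space of the data: a point of $\Spf R_\eta$, the pointed curve $(\widetilde C,\Sigma)$, and the map $f$ from $C'$ to the fiber. There are no infinitesimal automorphisms, since $f$ is birational onto $C$. For the same reason, the map
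$$H^1(C,T|_C)\to H^1(C',f^*T)$$
is surjective, where $T$ is the relative tangent bundle. By Lemma \ref{reg}, the obstructions to deforming $f$ are cancelled by moving in the base. So $\cD$ is smooth of dimension
$$\dim R+\chi(C',f^*T)-\chi(\widetilde C,T_{\widetilde C}(-\Sigma))=\dim R+c(C)-\epsilon,$$
where $\epsilon$ is $0$, $1$, or $2$ in the three cases. The slice, with multiplicities $m_i$, defines a map $\cD\to S_\eta$.

The data are defined over a finite extension of the residue field of $S$ at $\eta$. By base change, we obtain a family over a finite flat local cover $F'\to F_\eta$. The finite map $F'\to S_\eta$ thus factors through $\cD$. Therefore, $\dim\eta=\dim F'\leq\dim\cD$, which proves (i).

For (ii), take $C'=\widetilde C$. The closed fiber of $\cD\to S_\eta$ parameterizes maps into a fixed infinitesimal neighborhood of $C$ by (b). Its reduced scheme is a point, since normalizations of $C$ do not vary. Hence, $\cD\to S_\eta$ is finite. The image lies in the preimage of $Z^-$, which is $F_\eta$. We find $\dim\eta\geq\dim R+c(C)$, and (i) applies.
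\end{proof}

For semi-Fano $z$, we have $c(C)\leq c(z)$. Lemma \ref{dim} therefore has the following consequence for regular problems.
\begin{itemize}
\item[($*$)] The set $Z\setminus Z^-$ has dimension at most $e$. The cycles over its points of dimension $e$ are sums $\sum m_iC_i$ of disjoint nonsingular curves satisfying $(m_i-1)\,c(C_i)=0$.
\end{itemize}
Thus, $A_e(Z\setminus Z^-)$ has a finite basis given by the components of dimension $e$. By Lemma \ref{loc}, the coefficient of a component in $(\GW,\PT)$ is a matched pair if the local problems at its generic point are matched.

\subsection{Negative curves}\label{neg}

Consider the algebraic problem of a single 3-fold $X$, so $B$ is a point. Extend it to a regular problem over $R[[b_1,\dots,b_r]]$ by Lemma \ref{reg}. Let $\iota^!$ denote the Gysin restriction to $b=0$. The set $Z^-$ may have dimension greater than $e$, but it does not contribute.

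\begin{lm}\label{van}
The map $\iota^!$ annihilates $A_*(Z^-)$.
\end{lm}

\begin{proof}
Let $V$ be an irreducible component of $Z^-$. By Lemma \ref{dim}(ii), the geometric generic fiber of $Y$ over $V$ contains a nonsingular connected curve $C$ with $c(C)<0$ and degree at most $d$. Let $g$ be its genus. Choose a proper surjection $V'\to V$, with $V'$ integral, over which $C$ extends to a flat family of subschemes of $Y$. Let $V'_0\subset V'$ be the locus $b=0$. It suffices to prove that $\iota^!:A_*(V')\to A_*(V'_0)$ vanishes.

Let $\mathfrak V_g$ be the closure of the locus of nonsingular genus $g$ curves in the algebraic stack of all proper curves \cite{Stacks}. It has pure dimension $3g-3$. Let $Q$ be the preimage of $\mathfrak V_g$ in the Hilbert scheme of curves on $X$ with the numerical invariants of $C$. Then $Q$ is projective over $K$, and the family defines maps $V'\to\mathfrak V_g$ and $V'_0\to Q$.

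The map $Q\to\mathfrak V_g$ is open in a space of morphisms to $X$. It has a perfect obstruction theory with tangent complex
$$R\pi_*T_X=[E_0\to E_1]$$
of rank $c(C)+3-3g$. The associated cone $C_Q\subset E_1$ satisfies
\begin{equation}\label{small}
\dim C_Q=3g-3+\rk E_0=\rk E_1+c(C)<\rk E_1 .
\end{equation}

On $V'_0$, the Kodaira-Spencer classes of the $\partial/\partial b_i$ define a morphism $\oh^r\to R\pi_*T_X[1]$. It is represented by an extension
$$0\to E_0\to W\to\oh^r\to0$$
and a map $W\to E_1$ extending the differential. By regularity, $W\to E_1$ is surjective. Let $C_W\subset W$ be the preimage of the normal cone of $V'_0$ in $V'$.

We claim $C_W$ maps into $C_Q$. We may check the claim after completing at a closed point of $V'_0$. The deformations of the curve in $\mathfrak V_g$, together with its embedding in $\fX$, are cut out by an equation
$$\sigma(y)+\kappa(y)\,b+O(b^2)=0$$
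with values in $E_1$. Here, $y$ varies in a formal scheme smooth over $\mathfrak V_g\times\Spf R$, the section $\sigma$ lifts the obstruction theory of $Q$, and $\kappa$ represents the Kodaira-Spencer morphism. On the deformation of $V'$ to the normal cone, we have $b=\varepsilon b'$ and hence
$$\sigma(y)/\varepsilon=-\kappa(y)\,b'+O(\varepsilon).$$
At $\varepsilon=0$, the left side lies in the normal cone of $\{\sigma=0\}$. The claim follows.

Let $\alpha\in A_*(V')$. By definition, $\iota^!\alpha$ is the intersection of a class on $C_W$ with the zero section of $W$. Since $W\to E_1$ is an affine bundle, every class on the preimage of $C_Q\times_QV'_0$ is a pull-back. Hence, $\iota^!\alpha$ is the intersection of a class $\alpha'$ on $C_Q\times_QV'_0$ with the zero section of $E_1$. By \cite[Proposition 3.3]{Ful}, it is the push-forward of
$$c_{top}(\xi)\cap\overline{\alpha'},$$
where $\xi$ is the universal quotient bundle on $\proj(E_1\oplus\oh)$ and the bar denotes closure.

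The bundle $\xi$ is pulled back from the projective closure of $C_Q$, whose dimension is less than $\rk\xi$ by \eqref{small}. Therefore, $c_{top}(\xi)$ acts by 0. Indeed, on a blow-up of the image of any given subvariety, $\xi$ is filtered by line bundles. These are differences of very ample bundles, and general sections of $\rk\xi$ very ample bundles have no common zero there.
\end{proof}

\section{The correspondence}

\subsection{Local problems}

\begin{Theorem}\label{local}
Every local problem with a semi-Fano cycle is matched.
\end{Theorem}

We argue by induction on the largest multiplicity $m$ of the cycle, for all fields $K$ at once. Assume the result for smaller multiplicities. For $m=1$, the assumption is empty.

By Lemmas \ref{reg} and \ref{prop}(ii), we may take the problem to be regular. Its cycles specialize to the given one, so their multiplicities are at most $m$. By ($*$), Lemma \ref{prop}(iii), and the induction hypothesis, we need only treat local problems with
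\begin{equation}\label{mC}
z=mC,\qquad C\text{ nonsingular and connected},\qquad c(C)\geq0,\qquad c(mC)=c(C).
\end{equation}
We complete the induction in Sections \ref{mult} and \ref{cone}.

\subsection{Multiple curves}\label{mult}

Consider a regular problem, not necessarily local, in which every $z_a$ is semi-Fano and either has multiplicities less than $m$ or is of the form $mC_a$ as in \eqref{mC}. Let $\widehat H$ be the formal Hilbert scheme of deformations of the curves $C_a$ in $\fX$. Taking $m$ disjoint copies of a curve defines a finite map from $\widehat H$ to a space of stable maps. Hence, $\widehat H$ is adic and finite over $\widehat S$, and algebraizes to a finite map
$$h:H\to Z .$$
By regularity, $H$ is a regular scheme of dimension $\dim R+c(C_a)=e$.

Suppose a cycle over a point of dimension $e$ has a component of multiplicity $m$. The cycle then equals $mC'$, and the cycle $C'$ specializes to some $C_a$. Normalize the closure of $C'$ over a discrete valuation ring. The special fiber is reduced, and is finite and birational over $C_a$, so it equals $C_a$. Hence, $C'$ is a point of $H$.

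If $H$ is connected, it is irreducible. The induction hypothesis then yields
\begin{equation}\label{delta}
(\GW,\PT)\equiv\delta\cdot h_*[H]
\end{equation}
modulo matched pairs. Since $h_*[H]$ is a nonzero cycle of top dimension, the pair of series $\delta$ is uniquely determined modulo matched pairs.

\begin{lm}\label{indep}
For a regular local problem with cycle \eqref{mC}, the class $\delta$ depends only upon $m$ and the closed fiber $\fX_0$. It is unchanged by extension of $K$.
\end{lm}

\begin{proof}
Two such problems, over $R_1$ and $R_2$, glue to a deformation of $\fX_0$ over $R_1\times_KR_2$. By Lemma \ref{ext}, the deformation extends to $R_1\widehat\otimes_KR_2$, and so do both systems of slices. The resulting problem is regular. The Gysin restriction to either $R_i$ sends $[H]$ to the fundamental class of the corresponding Hilbert scheme, since both schemes are regular of the expected dimension. Now apply parts (i) and (ii) of Lemma \ref{prop} to \eqref{delta}. The last assertion follows from Lemma \ref{prop}(ii) as well.
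\end{proof}

We denote the class by $\delta(\fX_0)$. It remains to prove $\delta(\fX_0)\equiv0$.

\begin{lm}\label{lin}
If $\widehat N$ is the completion of a rank 2 bundle $N$ along its zero section $C$, and $mC$ satisfies \eqref{mC}, then $\delta(\widehat N)\equiv0$.
\end{lm}

\begin{proof}
Let $B=\proj^r$ with $r$ large, and let
$$\mathcal X=\proj\big((N\boxtimes\oh_B(1))\oplus\oh\big)\to B .$$
Let $Z^{alg}$ consist of the cycles of degree $m$ over $C$ which miss the divisor at infinity. Then $Z^{alg}$ approximates the Borel construction of $Z_N$, and its virtual classes are the equivariant classes of Lemma \ref{lc}.

All these cycles are semi-Fano. Those with a component of multiplicity $m$ are the multiples of sections, which form the connected variety $H^{alg}=H^0(N)\otimes\oh_B(1)$. Hence, \eqref{delta} applies to a regular extension of the algebraic problem. Localizing at a closed point with cycle $mC$ shows that $\delta(\widehat N)\equiv0$ if $\delta\equiv0$.

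By the excess intersection formula, the Gysin restriction of $[H]$ is the pull-back of
$$c_{top}\big(H^1(N)\otimes\oh_B(1)\big)\cap[H^{alg}] .$$
The functional $\res$ takes the value $\pm1$ on this class. Restrict \eqref{delta} to $b=0$, apply the left inverse of Lemma \ref{prop}(iv), and apply $\res$. We find
$$(\res\GW,\res\PT)\equiv\pm\delta .$$
The left side is matched by Lemma \ref{lc}.
\end{proof}

\subsection{Deformation to the normal cone}\label{cone}

Let $\fX_0$ be the closed fiber of a local problem with cycle \eqref{mC}, and let $N$ be the normal bundle of $C$. Deformation to the normal cone gives a formal 3-fold over $K[[t]]$ with closed fiber $\widehat N$.

Choose slices on $\proj(N\oplus\oh)$ as in Section \ref{slices}. Add enough fibers of $N$, with their linear coordinates, to separate the elements of $H^0(N)$. By Lemma \ref{ext}, we obtain a local problem over $K[[t]]$ with cycle $mC$. Extend it to a regular problem, which is matched by Lemma \ref{lin}. By the choice of slices, the points of $H$ are embedded by their images in the base and their slices with multiplicity 1. Hence, $h$ is injective on geometric points.

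The constant family of curves $C$ defines a map $\Spec K[[t]]\to H$. Let $\eta$ be the image in $Z$ of the geometric generic point, with field $K'$. The local problem at $(\eta,mC)$ is regular, and its closed fiber is $\fX_0\widehat\otimes_KK'$. All other cycles over $\eta$ have multiplicities less than $m$, so their local problems are matched.

The preimage of $Z$ in $S_\eta$ has dimension at most $e$, so Lemma \ref{loc} is here an equality of cycles. The local problem at $(\eta,mC)$ is therefore matched as well. By Lemma \ref{indep},
$$\delta(\fX_0)\equiv\delta(\fX_0\widehat\otimes_KK')\equiv0 .$$
Every local problem with closed fiber $\fX_0$ and cycle $mC$ is the restriction of a regular one, and hence is matched. The proof of Theorem \ref{local} is complete. \qed

\subsection{Proof of Theorem \ref{cyc}}

Take the algebraic problem with $B$ a point and $Z^{alg}=\Chow(X,\beta)$. Extend it to a regular problem by Lemma \ref{reg}. Let $V_1,\dots,V_l$ be the closures of the components of dimension $e$ of $Z\setminus Z^-$. Let $(G_i,P_i)$ be the coefficient of $V_i$ in the restriction of $(\GW,\PT)$ to $Z\setminus Z^-$. By ($*$), Lemma \ref{loc}, and Theorem \ref{local}, each $(G_i,P_i)$ is matched of weight $c(\beta)$.

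By the excision sequence, all the coefficients of
$$\GW-\sum_iG_i\,[V_i]\qquad\text{and}\qquad\PT-\sum_iP_i\,[V_i]$$
come from $A_e(Z^-)$. By Lemma \ref{van}, they are annihilated by $\iota^!$. Let $\alpha_i\in A_{c(\beta)}(\Chow(X,\beta))$ be the image of $\iota^![V_i]$ under the left inverse of Lemma \ref{prop}(iv). By parts (ii) and (iv) of Lemma \ref{prop},
$$\GW(X)_\beta=\sum_iG_i\,\alpha_i,\qquad\PT(X)_\beta=\sum_iP_i\,\alpha_i .$$
Theorem \ref{cyc} is proven, and Theorem \ref{num} follows by Lemma \ref{ins}. \qed

\end{document}
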